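\documentclass[review]{elsarticle}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lema}{Lemma}[section]
\newtheorem{teo}[lema]{Theorem}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\der}{\Rightarrow^{*}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\begin{frontmatter}

\title{Co-context-free Artin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the co-word problem of $\BZ^2*\BZ$ is not context-free, as conjectured by Holt, Rees, R\"over and Thomas. We then determine, in terms of the underlying graph, all the Artin groups with context-free co-word problem: they are the direct products of free groups and dihedral Artin groups. In particular, Lehnert's conjecture holds for Artin groups.
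\end{abstract}

\end{frontmatter}

\section{Introduction}

The subject of this paper is the language of non-trivial words in an Artin group.

Let $G$ be a group with a finite symmetric generating set $\Sigma$. The {\bfseries co-word problem} of $G$ is the set of words over $\Sigma$ that do not represent the identity. The group is called {\bfseries co-context-free} if this set is a context-free language.

By the theorem of Muller and Schupp \cite{MS}, the word problem itself is context-free only for virtually free groups. Co-context-free groups, introduced by Holt, Rees, R\"over and Thomas \cite{HRRT}, form a much larger class. It is closed under direct products and contains Thompson's group $V$ \cite{LS}. Lehnert's conjecture, in the form given to it in \cite{BMN}, says that it consists exactly of the finitely generated subgroups of $V$.

Holt, Rees, R\"over and Thomas conjectured that the class is not closed under free products, and that $\BZ^2*\BZ$ is not co-context-free. The strongest evidence we know of is the theorem of Bleak and Salazar-D\'iaz \cite{BS} that $\BZ^2*\BZ$ does not embed in $V$. Corwin and Haymaker \cite{CH} deduced from it which right-angled Artin groups (RAAGs) embed in $V$. These results rest on the dynamics of $V$ on the Cantor set, and they do not apply to an arbitrary context-free grammar. As far as we know, the conjecture has remained open, and so has the classification of co-context-free RAAGs.

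Our approach to Artin groups is the one Almeida and Lima \cite{AL} used for subgroup separability. One reads off from the graph a special subgroup on three generators, and finds a forbidden RAAG inside it by means of the Generalized Tits Conjecture, in the cases proved by Jankiewicz and Schreve \cite{JS}. When there is no such subgroup, the graph decomposes and closure properties finish the argument. The submonoid membership problem has been treated along the same lines \cite{F,GN}. In those works the obstruction for RAAGs was already available. Here it has to be proved first.

All graphs are finite and simplicial, with edges labeled by integers greater than 1. The {\bfseries 2-join} of a family of graphs is obtained from their disjoint union by adding an edge labeled by 2 between any two vertices from different members. Let $\CC$ be the class of 2-joins of graphs each of which has no edges or has exactly two vertices. We prove the following.

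\medskip
{\bf Theorem A.}
{\it An Artin group $A(\Gamma)$ is co-context-free if and only if $\Gamma\in\CC$.}

\medskip
The obstruction is given by the next result, which confirms the conjecture of \cite{HRRT}.

\medskip
{\bf Theorem B.}
{\it The group $\BZ^2*\BZ$ is not co-context-free. In particular, a free product of co-context-free groups need not be co-context-free.}

\medskip
Since the finitely generated subgroups of $V$ are co-context-free, Theorem B contains the theorem of Bleak and Salazar-D\'iaz. It also gives Lehnert's conjecture for Artin groups; we make no claim about that conjecture in general.

\medskip
{\bf Corollary A.}
{\it For an Artin group $A$ the following are equivalent:
\begin{enumerate}
\item $A$ is co-context-free;
\item $A$ embeds in Thompson's group $V$;
\item $A$ has no subgroup isomorphic to $\BZ^2*\BZ$;
\item $A$ is a direct product of free groups and dihedral Artin groups.
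\end{enumerate}
In particular, the braid group $B_n$ is co-context-free if and only if $n\leq 3$.}

\medskip
Section 2 collects what we need on Artin groups, and section 3 does the same for co-context-free groups and grammars. The proofs are in section 4.

\section{Artin Groups}

The {\bfseries Artin group} $A(\Gamma)$ has the vertices of $\Gamma$ as generators, and one relation $uvu\cdots=vuv\cdots$, with $k$ letters on each side, for each edge $\{u,v\}$ labeled by $k$. When $k=2$ we say that $u$ and $v$ are {\bfseries 2-adjacent}. The group is a {\bfseries RAAG} if all the labels are 2, and it is {\bfseries dihedral} if $\Gamma$ is a single edge. The Artin group of a 2-join is the direct product of the Artin groups of its members.

By \cite{L}, a set of vertices generates a copy of the Artin group of the full subgraph on that set. These are the {\bfseries special subgroups}. A set of vertices is {\bfseries spherical} if the corresponding Coxeter group is finite, and {\bfseries irreducible} if its full subgraph is not a 2-join of two non-empty graphs. An Artin group is {\bfseries locally reducible} if its irreducible spherical sets have at most two elements.

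Given an Artin group $A$, let $R(A)$ be the RAAG with a generator $z_I$ for each non-empty irreducible spherical set $I$. Two generators $z_I$ and $z_J$ are declared to commute when one of $I,J$ contains the other, or when every vertex of $I$ is 2-adjacent to every vertex of $J$. The Generalized Tits Conjecture predicts that $R(A)$ embeds in $A$, with $z_I$ mapped to a central element of the special subgroup on $I$.

\begin{teo}[\cite{JS}]\label{teojs}
The group $R(A)$ embeds in $A$ if $A$ is locally reducible, or if $A$ is irreducible spherical of type other than $E_6$, $E_7$, $E_8$.
\end{teo}

As observed in \cite{AL}, this covers all the Artin groups on three generators. Indeed, such a group is locally reducible unless it is spherical of type $A_3$, $B_3$ or $H_3$.

\section{Co-context-free Groups}

We start with the known results.

\begin{teo}[\cite{HRRT}]\label{teoclosure}
Being co-context-free does not depend on the finite generating set, and it passes to finitely generated subgroups.
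\end{teo}

\begin{teo}[\cite{LS}]\label{teov}
Thompson's group $V$ is co-context-free.
\end{teo}

\begin{lema}\label{lemav}
A group with a finite index subgroup that is a direct product of finitely many finitely generated free groups embeds in $V$.
\end{lema}

\begin{proof}
It is well known that $V$ contains the finitely generated free groups. Splitting the Cantor set into $k$ cones shows that $V$ contains the permutational wreath product $V\wr S_k$, and hence $V^k$. Finally, a group with a subgroup $H$ of index $k$ embeds in $H\wr S_k$.
\end{proof}

A context-free language without the empty word is generated by a grammar in Chomsky normal form, whose rules are of the forms $X\to YY'$ and $X\to s$, with $X,Y,Y'$ nonterminals and $s$ a letter \cite{HU}. A derivation of a word $W$ is then a binary tree with nodes labeled by nonterminals.

The {\bfseries positions} of $W$ are the integers $0,\dots,|W|$, position $i$ being just after the $i$-th letter. Each node {\bfseries covers} the non-empty factor between two positions, its left and right {\bfseries ends}. Two nodes are either nested or cover non-overlapping factors. So a node with an end in the interior of the factor covered by $\nu$ lies below $\nu$. A {\bfseries chain} is a set of pairwise nested nodes.

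The next lemma is the usual first step in the proof of Ogden's lemma \cite{O}.

\begin{lema}\label{lemachain}
Suppose that at least $4^k$ letters of $W$ are marked. Then there are a chain of $k$ nodes and a side, left or right, such that each end of these nodes on that side lies between two marked letters, and any two of these ends are separated by a marked letter.
\end{lema}

\begin{proof}
Go down from the root, always choosing a child that covers at least half of the marked letters of its parent. At least $2k$ steps leave out a marked letter, and $k$ of them do so on the same side. Take the nodes reached by these $k$ steps.
\end{proof}

\section{Proof of new results}

Until Theorem B is proved we let
$$G=\langle a,b,t \mid ab=ba\rangle,\qquad P=\langle a,b\rangle\simeq\BZ^2,$$
and we write $\bar x\in G$ for the {\bfseries value} of a word $x$ in $a^{\pm1},b^{\pm1},t^{\pm1}$. We assume, for a contradiction, that the co-word problem of $G$ is generated by a grammar in Chomsky normal form with $m$ nonterminals. We will construct a word $W$ of non-trivial value, and enlarge a derivation of $W$ to a derivation of a word of value 1.

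For a nonterminal $X$, let $S_X\subset G$ be the set of values of the words derived from $X$. A {\bfseries loop} at $X$ is a derivation $X\der xXy$, possibly the trivial one, and its {\bfseries spine} is the path of nodes from the upper $X$ to the lower one. Loops at $X$ can be composed, so
$$M_X^{l}=\{\bar x \mid X\der xXy,\ \bar y=1\},\qquad M_X^{r}=\{\bar y \mid X\der xXy,\ \bar x=1\}$$
are submonoids of $G$. We denote their groups of units by $H_X^l$ and $H_X^r$.

Consider a word $W$ together with a derivation from the start symbol, and let $g(i)$ be the value of its prefix of length $i$. If $i$ is the left end of a node $\nu$ labeled by $X$, we put
$$M(\nu,i)=g(i)M_X^lg(i)^{-1},\qquad H(\nu,i)=g(i)H_X^lg(i)^{-1}.$$
For a right end we use $M_X^r$ and $H_X^r$ instead. Suppose that $i_1<\dots<i_k$ are ends of nodes $\nu_1,\dots,\nu_k$ and that $e_s\in M(\nu_s,i_s)$ for each $s$. Insert the corresponding loops at these nodes. The sides of value 1 have no effect on the value, so the grammar generates a word of value $e_1\cdots e_k\overline W$. Therefore
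\begin{equation}\label{eqsound}
e_1\cdots e_k\overline W\neq 1.
\end{equation}

Two nested nodes $\nu$ and $\nu'$ with the same label $X$, with $\nu'$ below $\nu$, bound a loop $X\der xXy$. We call it {\bfseries closed} if $\bar x=\bar y=1$. Let $z$ be one of the sides $x,y$. A node with an end in the interior of $z$ either belongs to the spine or covers a factor of $z$. In the second case we call it {\bfseries inner}.

\begin{lema}\label{lemaclosed}
Suppose that the loop is closed. Let $i_0$ be the end of $\nu$ on the side of $z$, and put $M=M(\nu,i_0)$ and $H=H(\nu,i_0)$.
\begin{enumerate}
\item If a node $\mu$ has an end $i$ in the interior of $z$, then $H(\mu,i)\leq H$. Equality holds if $\mu$ belongs to the spine.
\item If $\mu$ is an inner node with label $Y$ and ends $i<i'$, then $g(i)S_Yg(i')^{-1}\subset M$.
\end{enumerate}
\end{lema}

\begin{proof}
The function $g$ takes the value $g(i_0)$ at both extremities of $z$. Suppose we alter the loop so that the factor of $z$ between positions $i\leq i'$ is replaced by a word of value $s$, and otherwise only words of value 1 are inserted. The new loop shows that $g(i)sg(i')^{-1}\in M$. Inserting loops at $\mu$ gives the inclusion in (1), and replacing the subtree at $\mu$ gives (2).

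Now let $\mu$ belong to the spine, with label $Y$. We treat $z=x$, the other case being its mirror image. Split the loop as $X\der x_1Yy_1$ and $Y\der x_2Xy_2$. Any loop $X\der uXu'$ with $\bar u'=1$ gives
$$Y\der x_2ux_1\,Y\,y_1u'y_2,$$
whose sides have values $\bar x_1^{-1}\bar u\bar x_1$ and $1$. Since $g(i)=g(i_0)\bar x_1$, we get $M\subset M(\mu,i)$.
\end{proof}

We next show that the grammar cannot keep track of both coordinates of $P$ along a suitable closed path. Put $c_0=2^{m+1}$, $c=4mc_0$ and
$$T=T_1T_2T_3,\qquad\text{where } T_i=a^{c^i}b^{c^i}a^{-c^i}b^{-c^i}.$$
We call the twelve maximal powers of a letter in $T$ its {\bfseries segments}. Cyclically consecutive segments are perpendicular. Three sizes are used so that the cyclic sequence of lengths differs from its reverse.

\begin{lema}\label{lemaplane}
Let $X\der xXy$ be a loop in which each of $x$ and $y$ is a power, possibly empty, of a cyclic permutation of $T$. If $x$ is non-empty then $H_X^l\cap P\neq1$. If $y$ is non-empty then $H_X^r\cap P\neq 1$.
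\end{lema}

\begin{proof}
By symmetry, we may suppose that $x$ is non-empty and $H_X^l\cap P=1$. The pairs of values of loops at $X$ that lie in $P\times P$ form a commutative monoid. Let $\Lambda$ be its group of units. By assumption, the second projection is injective on $\Lambda$.

Repeat the given loop indefinitely in both directions, so that its spine becomes a bi-infinite sequence of nodes. Every finite portion lies in a power of the loop, and both sides of that power have value 1. This gives two sources of elements of $\Lambda$.
\begin{enumerate}
\item[(i)] If two nodes of the spine have the same label, the pair of values of the loop between them belongs to $\Lambda$. To see this, repeat that loop, or delete it.
\item[(ii)] If two nodes inside the left side have the same label and cover words of values $s$ and $s'$, then $(s's^{-1},1)\in\Lambda$. To see this, replace either subtree by the other. The same holds on the right side, with $(1,s's^{-1})$.
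\end{enumerate}

Every node inside the left side covers fewer than $c_0$ letters. Otherwise some node covers at least $2^m$ and fewer than $c_0$ letters, and its subtree has two nested nodes with the same label. They cover words of different lengths. These words meet at most two segments, so they are geodesics in $P$ and have different values. This contradicts (ii).

Assign each position to the segment that contains the next letter. By the previous paragraph, the left ends of the nodes of the spine include at least $|\sigma|/c_0\geq 4m$ distinct positions on each segment $\sigma$ of the left side. By (i), the first projection of $\Lambda$ contains non-trivial powers of $a$ and of $b$. Since $\Lambda$ has rank at most 2, the first projection is also injective, and $y$ is non-empty. So the previous paragraph, and the count of ends, apply to the right side as well.

A {\bfseries stretch} is a non-empty set consisting of all the nodes of the spine with left end on a given segment $\sigma$ and right end on a given segment $\sigma'$. Call it {\bfseries long} if it has more than $m$ nodes. By (i), a long stretch gives an element of $\Lambda$ whose coordinates are non-trivial and parallel to $\sigma$ and $\sigma'$. Since the first projection is injective, $\sigma$ cannot form long stretches with two perpendicular segments.

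While the left end is on $\sigma$, the right end visits some consecutive segments. Each of them except the first and the last is visited completely, and so forms a long stretch with $\sigma$. Hence $\sigma$ takes part in at most three stretches, and at most one of them is long. They have at least $4m$ nodes in total, so exactly one is long. The same is true of the segments of the right side. Thus the long stretches define an order-reversing bijection between the segments of the two sides.

Let $\sigma$ and $\sigma'$ correspond under this bijection. By (i) and the injectivity of the second projection, at most $m$ nodes of their stretch share a right end. Hence
$$|\sigma|/c_0\leq m|\sigma'|+2m\leq 3m|\sigma'|,$$
so $|\sigma|<c|\sigma'|$. Symmetrically $|\sigma'|<c|\sigma|$, and therefore $|\sigma|=|\sigma'|$. But in the powers of $T$ a segment of length $c^2$ occurs immediately after one of length $c$, and never immediately before one. This is a contradiction.
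\end{proof}

We now attach a finite family of subgroups to the grammar. For a nonterminal $Y$, put $\Delta_Y=\{d\in\BZ\mid a^d\in S_Y\}$. We call $d\in \Delta_Y$ {\bfseries extreme} if it is the least or the greatest element. Let $U(Y,d)$ be the group of units of the submonoid of $G$ generated by $S_Ya^{-d}$.

For each of the two signs, if $Y$ has a loop with values $(a^k,a^{-k})$ for some $k\neq0$ of that sign, fix one such $k$. Then $a^kU(Y,d)a^{-k}\leq U(Y,d)$, so
$$K(Y,k,d)=\bigcup_{s\geq0}a^{-sk}\,U(Y,d)\,a^{sk}$$
is a subgroup normalized by $a^k$. Let $\CK$ consist of the conjugates, by powers of $a$, of
\begin{itemize}
\item the groups $K(Y,k,d)$ with $d$ extreme;
\item those groups $H_X^l$ and $H_X^r$ that are normalized by a non-trivial power of $a$.
\end{itemize}
The family $\CK$ is finite. So we may choose $\kappa\geq1$ with three properties: $a^\kappa$ normalizes every $K\in\CK$; $a^\kappa$ belongs to every $K\in\CK$ with $K\cap\langle a\rangle\neq1$; and, whenever $|\Delta_Y|\geq2$, $\kappa$ is a multiple of the difference of two distinct elements of $\Delta_Y$.

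Call a subgroup of $G$ {\bfseries rich} if it meets every conjugate of $P$ non-trivially. This property is invariant under conjugation. Since $\CK$ is finite, there is a non-empty finite set $Q$ of words such that
\begin{equation}\label{eqrich}
\text{if $K\in\CK$ and $K\cap\bar qP\bar q^{-1}\neq1$ for all $q\in Q$, then $K$ is rich.}
\end{equation}
Let $\CK_0$ be the set of rich $K\in\CK$ with $K\cap\langle a\rangle=1$.

The commutator constructions in Lemmas \ref{lemagamma} and \ref{lemaw} are adapted from those that Bleak and Salazar-D\'iaz \cite{BS} carried out in $V$. We write $[u,v]=u^{-1}v^{-1}uv$.

\begin{lema}\label{lemagamma}
There is $\gamma\in G\setminus P$ that belongs to every member of $\CK_0$.
\end{lema}

\begin{proof}
Each $K\in\CK_0$ contains an element of $P\setminus\langle a\rangle$ and is normalized by $a^\kappa$. So some finite index subgroup $P_0\leq P$ normalizes all the members $K_1,\dots,K_r$ of $\CK_0$.

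Start with $\gamma_0=t$, and suppose that $\gamma_s\notin P$ belongs to $K_1,\dots,K_s$. Since $K_{s+1}$ is rich, there are non-trivial $u,v\in P_0$ with $u\in K_{s+1}$ and $\gamma_sv\gamma_s^{-1}\in K_{s+1}$. Put
$$\gamma_{s+1}=[u,\gamma_sv\gamma_s^{-1}]\in K_{s+1}.$$
For $i\leq s$, the image of $\gamma_{s+1}$ in $N_G(K_i)/K_i$ is that of $[u,v]=1$, so $\gamma_{s+1}\in K_i$. The subgroups $P$ and $\gamma_sP\gamma_s^{-1}$ generate their free product, so $\gamma_{s+1}\notin P$. Take $\gamma=\gamma_r$.
\end{proof}

Fix such a $\gamma$. The family $\CK_0$ is invariant under conjugation by $a$. So if $K(Y,k,d)\in\CK_0$, it contains $a^e\gamma a^{-e}$ for every $e$. Considering the residues of $e$ modulo $k$, we find an integer $C_0\geq1$ such that, for all $K(Y,k,d)\in\CK_0$ with $d$ extreme,
\begin{equation}\label{eqfar}
a^e\gamma a^{-e}\in U(Y,d)\quad\text{whenever $e$ has the sign of $k$ and $|e|\geq C_0$.}
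\end{equation}
We also require that $C_0\geq|d|$ for every extreme element $d$ of every $\Delta_Y$.

For an integer $L\geq1$, to be chosen last, put
$$E=\prod_{q\in Q}q\,T^Lq^{-1}.$$
The displayed factors $T^L$ will be called {\bfseries tests}. The set $\Phi$ of values of the prefixes of $E$ is finite and does not depend on $L$. Put
$$k_0=m(2|\Phi|+2)+1,\qquad C_1=4^{k_0}.$$
Choose a common multiple $n$ of $\kappa$ and $C_1!$ with $n\geq4C_0+C_1$, and put $\beta=a^n$. For $p\in G$ and $j\in\{1,2,3\}$, let
$$\CT(p,j)=\{\,p\beta p^{-1},\ p\gamma p^{-1},\ p\beta^j\gamma\beta^{-j}p^{-1}\,\}.$$

\begin{lema}\label{lemaw}
There are $w\in G\setminus\{1\}$, a finite set $F\subset G\times\{1,2,3\}$ and $\lambda\geq1$ with the following property. Whenever one element is chosen from each $\CT(p,j)$ with $(p,j)\in F$, the element $w^{-1}$ is a product of at most $\lambda$ of the chosen elements and their inverses.
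\end{lema}

\begin{proof}
Put
$$\delta_j=\beta^{-j}\gamma\beta^j,\qquad \sigma=\delta_0\delta_1^{-1},\qquad\tau=\delta_2\delta_3^{-1},\qquad w=[\sigma,\tau]^3.$$
The centralizer of $\beta$ is $P$, so $\beta$ and $\gamma$ do not commute. By the theorems of Kurosh and Grushko they freely generate a free group. Hence $w\neq1$.

Let $H\leq G$ be a subgroup that meets $\CT(p,j)$ for all $p\in G$ and all $j\in\{1,2,3\}$. We claim that $w$ acts trivially on the right cosets of $H$, so that $w\in H$.

Write $\supp\gamma=\Omega\sqcup\Omega'$, where $\beta$ moves the points of $\Omega$ and fixes those of $\Omega'$. The hypothesis says that $\Omega\beta^j$ misses $\supp\gamma$ for $j=1,2,3$. So the sets $\Omega$, $\Omega\beta$, $\Omega\beta^2$, $\Omega\beta^3$ and $\Omega'$ are pairwise disjoint. Moreover $\supp\delta_j=\Omega\beta^j\cup\Omega'$, and $\omega\delta_j=\omega\gamma\beta^j$ for $\omega\in\Omega'$.

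If $\omega\in\Omega'$ and $\omega\gamma\in\Omega'$, then $\sigma$ and $\tau$ fix $\omega$. It follows that
$$I:=\supp\sigma\cap\supp\tau=\{\omega\in\Omega'\mid\omega\gamma\in\Omega\},\qquad I\sigma\subset\Omega,\qquad I\tau\subset\Omega\beta^2.$$
Let $\iota$ be the involution that exchanges $\omega$ and $\omega\tau$ for each $\omega\in I$. It agrees with $\tau$ on $\supp\sigma$, so $\tau^{-1}\sigma\tau=\iota\sigma\iota$ and $[\sigma,\tau]=(\sigma^{-1}\iota\sigma)\iota$. The involution $\sigma^{-1}\iota\sigma$ exchanges $\omega\sigma$ and $\omega\tau$ for each $\omega\in I$. Hence $[\sigma,\tau]$ is a product of 3-cycles on the disjoint sets $\{\omega,\omega\sigma,\omega\tau\}$, which proves the claim.

By the claim, every choice of one element from each $\CT(p,j)$ yields an expression for $w^{-1}$. That expression involves only finitely many of the choices. The space $\prod_{p,j}\CT(p,j)$ is compact, so finitely many expressions suffice. This gives $F$ and $\lambda$.
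\end{proof}

We can now write down the word $W$. Fix words representing $w$ and the elements $p$ that occur in $F$, and denote them by the same letters. For an integer $N\geq1$, put
$$O_j=E\,a^{jn}\,E\,a^{-jn},\qquad W=\Bigl(\prod_{(p,j)\in F}p\,O_j^N\,p^{-1}\Bigr)^{\lambda3^{|F|}}w.$$
We call each copy of the bracket a {\bfseries round}, and each displayed factor $O_j^N$ a {\bfseries run} of type $(p,j)$.

The set $\Theta$ of values of the prefixes of $W$ depends neither on $N$ nor on $L$. Take $N=4^{4m|\Theta|^2+1}$. The number $s_0$ of tests in $W$ and the number $s_1$ of letters outside the tests are now fixed, whatever $L$ is. Take
$$L=4^{k_1},\qquad k_1=m|T|\,(s_0|T|+s_0+s_1+1)+1.$$
Since $\overline W=w\neq1$, the word $W$ has a derivation. We fix one.

\begin{lema}\label{lematest}
In the interior of each test there is an end $i$ of a node $\mu$ such that $H(\mu,i)\cap g(i)Pg(i)^{-1}\neq1$.
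\end{lema}

\begin{proof}
Mark the letters of the test. Lemma \ref{lemachain} gives a chain of $k_1$ nodes whose ends on one side are distinct interior positions of the test. For each node, record its label and the residue of that end modulo $|T|$. If the other end is interior to some test, record also that test and the residue of the end modulo $|T|$. If it is not, record the end itself.

There are fewer than $k_1$ possible records, so two of the nodes have the same one. Both sides of the loop between them are powers of cyclic permutations of $T$, and the side that contains marked letters is non-empty. Now apply Lemma \ref{lemaplane}.
\end{proof}

The next lemma is the main step.

\begin{lema}\label{lemarun}
In each run of type $(p,j)$ there is an end $i_0$ of a node $\nu$ such that $H(\nu,i_0)$ meets $\CT(p,j)$.
\end{lema}

\begin{proof}
Mark the first letter of each copy of $O_j$ in the run. Lemma \ref{lemachain} gives a chain of $4m|\Theta|^2+1$ nodes. Keep every fourth one. Two of the nodes kept have the same label, and $g$ takes the same value at their left ends and the same value at their right ends. They bound a closed loop, one of whose sides $z$ lies in the run and contains three consecutive copies of $O_j$.

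Let $\nu$, $i_0$, $M$ and $H$ be as in Lemma \ref{lemaclosed}, and put
$$M'=p^{-1}Mp,\qquad H'=p^{-1}Hp,\qquad h=jn.$$
We must show that $H'$ contains $\beta$, $\gamma$ or $a^h\gamma a^{-h}$.

The run consists of copies of $E$ alternating with {\bfseries passages} $a^{\pm h}$. On a copy of $E$, extremities included, $g$ takes values in $p\Phi\cup pa^h\Phi$. On a passage it takes values $pa^i$ with $0\leq i\leq h$, and we call $i$ the {\bfseries height} of the position.

Now mark instead the $C_1$ letters between heights $2C_0$ and $2C_0+C_1$ in the first passage of the middle copy of $O_j$. Lemma \ref{lemachain} gives a chain of $k_0$ nodes whose ends on one side are at distinct heights in this range. We call them the {\bfseries marked ends}. Each of these nodes is of one of three kinds:
\begin{itemize}
\item it belongs to the spine of the closed loop;
\item it is inner, and its other end lies on a copy of $E$;
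\item it is inner, and its other end is interior to a passage.
\end{itemize}
Sort the nodes by label and by kind, and those of the second kind also by the value of $g$ at the other end. There are at most $m(2|\Phi|+2)<k_0$ classes. So two nodes $\mu$ and $\mu'$, with $\mu'$ below $\mu$, are in the same class. Let $Y$ be their label. There are three cases.

\begin{enumerate}
\item {\bfseries $\mu$ and $\mu'$ belong to the spine.}

Let $i\neq i'$ be the heights of the marked ends, and let $H_Y$ be $H_Y^l$ or $H_Y^r$ according to their side. By Lemma \ref{lemaclosed}(1),
$$H'=a^iH_Ya^{-i}=a^{i'}H_Ya^{-i'}.$$
So $H_Y$ is normalized by $a^{i-i'}$, and $H'\in\CK$.

The middle copy of $O_j$ begins with a copy of $E$, at a position where $g=p$. Apply Lemma \ref{lematest} to its tests, and then Lemma \ref{lemaclosed}(1). We get $H'\cap\bar qP\bar q^{-1}\neq1$ for all $q\in Q$, so $H'$ is rich by \eqref{eqrich}. If $H'\in\CK_0$ then $\gamma\in H'$. Otherwise $a^\kappa\in H'$, and so $\beta\in H'$.

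\item {\bfseries $\mu$ and $\mu'$ are inner, and $g$ has the same value at their other ends.}

Again let $i\neq i'$ be the heights of the marked ends. The values of the factors covered by $\mu$ and $\mu'$ both lie in $S_Y$. Apply Lemma \ref{lemaclosed}(2) to each node, with the value of the other. This shows that $a^{i-i'}$ and $a^{i'-i}$ belong to $M'$. Since $0<|i-i'|\leq C_1$ and $C_1!$ divides $n$, we have $\beta\in H'$.

\item {\bfseries $\mu$ and $\mu'$ are inner, and all their ends are interior to passages.}

Let the left and right ends of $\mu$ have heights $i$ and $i+d$, and let those of $\mu'$ have heights $i'$ and $i'+d'$. Then $d,d'\in\Delta_Y$, and Lemma \ref{lemaclosed}(2) gives
\begin{equation}\label{eqwindow}
a^i(S_Ya^{-d})a^{-i}\subset M',\qquad a^{i'}(S_Ya^{-d'})a^{-i'}\subset M'.
\end{equation}

\begin{enumerate}
\item {\bfseries $d\neq d'$, or $d$ is not extreme.}

By \eqref{eqwindow}, the submonoid $\{e\mid a^e\in M'\}$ of $\BZ$ contains $\Delta_Y-d$ and $\Delta_Y-d'$. It has elements of both signs, so it is a subgroup. It therefore contains all the differences of elements of $\Delta_Y$. Since $|\Delta_Y|\geq2$, it contains $\pm\kappa$, and so $\beta\in H'$.

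\item {\bfseries $d=d'$, and $d$ is extreme.}

The marked ends have different heights, so $i\neq i'$. The loop between $\mu$ and $\mu'$ has values $(a^{i'-i},a^{i-i'})$. Hence $K=K(Y,k,d)\in\CK$ is defined for some $k$ of the sign of $i'-i$. By \eqref{eqwindow},
$$a^i\,U(Y,d)\,a^{-i}\leq H'.$$

The node $\mu$ is not contained in a single passage, since that would give $|d|>|d'|$. So it covers a copy of $E$, which begins at a position where $g=pa^{h_0}$, with $h_0\in\{0,h\}$. Let $q\in Q$. The node that Lemma \ref{lematest} provides for the corresponding test of this copy lies below $\mu$. Inserting loops there, we find $v\in P\setminus\{1\}$ with
$$a^{h_0-i}\,\bar qv^{\pm1}\bar q^{-1}\,a^{i-h_0}\in S_Ya^{-d}$$
for both signs. So $a^{i-h_0}Ka^{h_0-i}$ meets $\bar qP\bar q^{-1}$ non-trivially for all $q\in Q$. By \eqref{eqrich} this group is rich, and hence so is $K$.

If $K\notin\CK_0$ then $a^\kappa\in K$. It follows that $a^\kappa\in U(Y,d)$, and so $\beta\in H'$.

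Suppose that $K\in\CK_0$. One of $i$ and $i+d$ is the height of a marked end, and $|d|\leq C_0$. Hence $C_0\leq i\leq h-C_0$. If $k>0$, then \eqref{eqfar} with $e=h-i$ gives $a^h\gamma a^{-h}\in H'$. If $k<0$, then \eqref{eqfar} with $e=-i$ gives $\gamma\in H'$.
\end{enumerate}
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem B]
Use Lemma \ref{lemarun} to select, in each run of type $(p,j)$, an end $i_0$ of a node $\nu$ and an element of $H(\nu,i_0)\cap\CT(p,j)$. In this way each round chooses one element from each $\CT(p,j)$ with $(p,j)\in F$. There are $\lambda3^{|F|}$ rounds and at most $3^{|F|}$ possible choices, so $\lambda$ rounds make the same choice.

By Lemma \ref{lemaw} we have $w^{-1}=e_1\cdots e_k$, where $k\leq\lambda$ and each $e_s$ is a chosen element or its inverse. In the $s$-th of those $\lambda$ rounds there is an end $i_s$ of a node $\nu_s$ with $e_s\in H(\nu_s,i_s)$. Then $i_1<\dots<i_k$ and
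$$e_1\cdots e_k\overline W=w^{-1}w=1,$$
which contradicts \eqref{eqsound}. So $\BZ^2*\BZ$ is not co-context-free. On the other hand, $\BZ^2$ and $\BZ$ are co-context-free by Lemma \ref{lemav} and Theorems \ref{teoclosure} and \ref{teov}.
\end{proof}

We return to Artin groups, and locate $\BZ^2*\BZ$ in a special subgroup on three generators, as in \cite{AL}.

\begin{lema}\label{lemapoison}
If $\Gamma\notin\CC$, then $A(\Gamma)$ contains $\BZ^2*\BZ$.
\end{lema}

\begin{proof}
Let $\Gamma^*$ be the graph with the same vertices as $\Gamma$, in which two distinct vertices are joined when they are not 2-adjacent in $\Gamma$. Then $\Gamma$ is the 2-join of its full subgraphs on the components of $\Gamma^*$. Since $\Gamma\notin\CC$, one of these full subgraphs, say $\Gamma_0$, has an edge and at least three vertices. We distinguish two cases.
\begin{enumerate}
\item {\bfseries $\Gamma_0$ has an edge $\{u,v\}$ with label greater than 2.}

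The corresponding component of $\Gamma^*$ is connected, so some third vertex $s$ is not 2-adjacent to one of $u,v$, say to $u$. Let $B$ be the special subgroup generated by $u,v,s$. The set $\{u,v\}$ is irreducible and spherical. In the defining graph of $R(B)$, the vertices $z_{\{u\}}$ and $z_{\{u,v\}}$ are adjacent, and $z_{\{s\}}$ is adjacent to neither. So they generate $\BZ^2*\BZ$. By Theorem \ref{teojs}, $R(B)$ embeds in $B\leq A(\Gamma)$.

\item {\bfseries All the edges of $\Gamma_0$ are labeled by 2.}

The corresponding component of $\Gamma^*$ is connected and not complete, so it contains a full path $u,s,v$. In $\Gamma$ the vertices $u$ and $v$ are 2-adjacent, and $s$ is adjacent to neither. The special subgroup they generate is $\BZ^2*\BZ$.
\end{enumerate}
\end{proof}

\begin{lema}\label{lemapositive}
A direct product of finitely many finitely generated free groups and dihedral Artin groups embeds in $V$.
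\end{lema}

\begin{proof}
A dihedral Artin group with label $k$ has the presentation $\langle x,y\mid x^2=y^k\rangle$ if $k$ is odd, and $\langle x,y\mid [x,y^{k/2}]=1\rangle$ if $k$ is even. So it is a central extension of a free product of two cyclic groups by $\BZ$. The extension splits over a free subgroup of finite index. Hence the group is virtually the product of a finitely generated free group and $\BZ$, and Lemma \ref{lemav} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
If $\Gamma\in\CC$, then $A(\Gamma)$ is a direct product of free groups and dihedral Artin groups. It embeds in $V$ by Lemma \ref{lemapositive}, so it is co-context-free by Theorems \ref{teoclosure} and \ref{teov}.

If $\Gamma\notin\CC$, then $A(\Gamma)$ contains $\BZ^2*\BZ$ by Lemma \ref{lemapoison}. It is not co-context-free by Theorem B and Theorem \ref{teoclosure}.
\end{proof}

\begin{proof}[Proof of Corollary A]
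Lemma \ref{lemapositive} gives (4)$\Rightarrow$(2), and Theorems \ref{teoclosure} and \ref{teov} give (2)$\Rightarrow$(1). Theorem B and Theorem \ref{teoclosure} give (1)$\Rightarrow$(3). If (3) holds, the underlying graph belongs to $\CC$ by Lemma \ref{lemapoison}, and (4) follows.

Finally, for $n\geq2$ the graph of $B_n$ is complete and irreducible, with $n-1$ vertices. So it belongs to $\CC$ exactly when $n\leq3$.
\end{proof}

\end{document}
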